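# Infraparticles in the Presence of a Dirac Sea: Mass Shell Properties of Planar Lattice QED

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider dynamical lattice fermions in a plane, coupled to the massless Maxwell field in three space dimensions. Pair creation and vacuum polarization are included. For every charge and sufficiently large mass, we construct an analytic mass shell over the whole Brillouin zone. We prove that the spectral measure of the electron obeys the Bloch–Nordsieck power law with the exact velocity-dependent exponent. An atom appears precisely when the electron carries the coherent photon cloud of its own group velocity.

## I. INTRODUCTION

Since Bloch and Nordsieck [1], one expects soft photons to turn the pole of the electron propagator into a branch point whose exponent depends on the velocity. A pole should return only if the electron is dressed with the coherent cloud belonging to that velocity [2, 3]. Such a particle is called an infraparticle [4]. In relativistic QED, Gauss' law excludes a sharp mass [5, 6], but this argument yields neither a mass shell nor an exponent.

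Mass shells and dressed states have been constructed in Nelson's model [7, 8] and in non-relativistic QED [9, 10]. Chen, Fröhlich and Pizzo [10] prove that the dressed ground states converge as the infrared cutoff is removed, and that $\nabla E$ is Hölder continuous. Later work gives $C^2$ regularity [11], analyticity in Nelson's model [12], and dressed states at all couplings for almost all momenta $|P|<1$ [13]. In all these models a conserved particle interacts with a free photon field.

With a Dirac sea, the electron line can run backwards in time, and the photons interact with each other everywhere in space. Charged states and the infrared behavior of such theories are studied in [14, 15]. Planar fermions coupled to the three-dimensional Maxwell field are treated to all orders of perturbation theory in [16]. Recent discussions of the threshold exponent in the physics literature are [17, 18]. We know of no earlier non-perturbative derivation of the mass shell and its exponent at non-zero momentum in a theory with pair creation.

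We give one for a lattice version of reduced QED [19], a model of a two-dimensional insulator in the quantized electromagnetic field. For arbitrary charge and large mass, we prove the following results.

- The electron has an analytic dispersion relation $E(P)$ on the whole Brillouin zone.
- Its two-point function behaves like $Ze^{-E(P)T}T^{-\beta}$, with the Bloch–Nordsieck exponent $\beta$.
- Among the coherent clouds labelled by velocities, exactly one restores the pole, namely that of $\nabla E(P)$.

The main difficulty is that the weights of electron paths are complex. The sum of their absolute values exceeds the answer by a factor exponential in $T$, whereas photon-mediated correlations decay only polynomially. We overcome this by proving that the effective action of the line, including all fermion loops, is analytic under translations of its future relative to its past. This expresses the fact that interacting photons cannot carry momentum without carrying a proportional amount of energy.

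The proof combines the complex Langevin equation [20], a decomposition of paths as in Ornstein–Zernike theory [21], and a complex version of Dobrushin's comparison theorem [22] based on Kirkwood–Salsburg equations [23].

The restrictions to a plane and to large mass are used in an essential way. We do not treat a sea filling three-dimensional space, the continuum limit, or scattering theory.

## II. DEFINITION OF THE MODEL

Space-time is $\mathbb Z^4$, with points $z=(t,x)$. We write $|z|_+=1+|z|$ and $\bar dk=d^3k/(2\pi)^3$, with $k\in[-\pi,\pi]^3$. Set
$$q_j=e^{ik_j}-1,\qquad \cosh\omega=1+\tfrac12|q|^2,\qquad \Pi=1-qq^*/|q|^2 .$$

The free non-compact Maxwell field in the Coulomb gauge is the centered Gaussian field on links with independent spatial and temporal parts and covariances
$$
\begin{aligned}
\mathbb E\,A_i(t,x)A_j(s,y)&=4\pi\alpha\int\bar dk\,e^{ik(x-y)}\,\Pi_{ij}\,\frac{e^{-\omega|t-s|}}{2\sinh\omega},\\
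\mathbb E\,A_0(t,x)A_0(s,y)&=4\pi\alpha\,\delta_{ts}\int\bar dk\,\frac{e^{ik(x-y)}}{|q|^2}.
\end{aligned}\tag{II.1}
$$
Here $\alpha>0$ is the fine structure constant. We write $A(J)$ for the pairing of $A$ with a current or a path. For conserved currents, Fourier transformation gives
$$Q(J,J'):=\mathbb E\,A(J)A(J')=4\pi\alpha\,(J,gJ'),\qquad g=(-\Delta_{\mathbb Z^4})^{-1}.\tag{II.2}$$

The fermions live on $\mathbb L=\mathbb Z\times\mathbb Z^2\times\{0\}$. Let $\tau_0=\mathrm{diag}(1,-1),\tau_1,\tau_2$ be the Pauli matrices, let $\tau_{-\nu}=-\tau_\nu$, and let $\uparrow\,=(1,0)$. The Wilson–Dirac operator is $D_A=1-\kappa K_A$, where
$$K_A(z+\nu,z)=(1+\tau_\nu)\,e^{iA(z,z+\nu)}$$
for the six unit steps $\nu$ in $\mathbb L$. The bare mass is $(2\kappa)^{-1}-3$.

We take $N\geq1$ species with operator $D_A$, and $N$ parity partners with operator $D_A^*$. For a box $\Lambda\subset\mathbb L$, integrating out the fermions gives
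$$\langle F\rangle_\Lambda=\mathbb E\big[F\,|\det D_{A,\Lambda}|^{2N}\big]\big/\,\mathbb E\,|\det D_{A,\Lambda}|^{2N}.$$

To define the clouds, fix a smooth radial function $\chi$ supported in $|k|<1$ and equal to one near $0$. For $u\in\mathbb R^2$ with $|u|\le\frac12$, and $\sigma>0$, put
$$\widehat J(k)=\big(\chi(k)-\chi(k/\sigma)\big)\frac{\Pi(k)u}{|k|-k\cdot u},\qquad \Phi^u(t,x)=\sum_{y\in\mathbb Z^3}J(y-x)\cdot A(t,y),$$
where $J(y)=\int\bar dk\,e^{iky}\widehat J(k)$. The factor $e^{\Phi^u}$ creates the Bloch–Nordsieck cloud of velocity $u$, with infrared cutoff $\sigma$. For $T\geq1$, the dressed two-point function is
$$G_u(T,x)=\lim_{\sigma\to0}\lim_{\Lambda\uparrow\mathbb L}\frac{\big\langle e^{\overline{\Phi^u(T,x)}}\,\big(\uparrow,D_{A,\Lambda}^{-1}((T,x),0)\uparrow\big)\,e^{\Phi^u(0,0)}\big\rangle_\Lambda}{\langle|e^{\Phi^u(0,0)}|^2\rangle_\Lambda}.\tag{II.3}$$
For small $\kappa$, these limits exist and are translation invariant; see Appendix B. We set $\widehat G_u(T,P)=\sum_xe^{-iPx}G_u(T,x)$. For $u=0$, this is the Coulomb gauge propagator.

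### A. Background

The model is reflection positive under $t\mapsto1-t$, by the argument of Osterwalder and Seiler [24]. Indeed, expand in the hopping terms crossing $t=\frac12$. Each term is a function times its reflection, multiplied by a factor $\exp(i\sum_xn_xA_0(0,x))$. This factor is independent of the rest and has positive expectation. The transverse field is a reversible Markov chain with a positive transition operator.

Hence the matrix $(\widehat G_u(1+t+t',P))_{t,t'\ge0}$ is positive semidefinite for every real $P$. Its entries are therefore real, and they are bounded for small $\kappa$. They are thus the moments of a positive measure on $[-1,1]$, the spectral measure of the transfer matrix $\mathcal T$ at momentum $P$. With the usual Hamiltonian $H=-\frac12\log\mathcal T^2$, we obtain a positive measure $\mu_{P,u}$ such that
$$\widehat G_u(2n+1,P)=\int e^{-2n\lambda}\,d\mu_{P,u}(\lambda).\tag{II.4}$$
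This is the energy distribution of the dressed electron of momentum $P$.

## III. STATEMENT OF THE MAIN RESULTS

For $n\in S^2$, let $f_v(n)=\dfrac{v-(n\cdot v)n}{1-n\cdot v}$, and define
$$\mathcal B(u,v)=\frac{\alpha}{4\pi^2}\int_{S^2}f_u\cdot f_v\,dn,\qquad \beta(u,v)=\frac{\alpha}{4\pi^2}\int_{S^2}|f_u-f_v|^2\,dn .$$
Evaluation at the normal to the plane shows that $\beta(u,v)=0$ only if $u=v$. For $u=0$,
$$\beta(0,v)=\frac\alpha\pi\Big(\frac1{|v|}\log\frac{1+|v|}{1-|v|}-2\Big).$$

**Theorem III.1.** *For every $\alpha>0$ and $N\ge1$ there is $\kappa_0>0$ such that the following hold for $0<\kappa<\kappa_0$.*

**($\mathscr I$1)** *For real $P$, the limit $E(P)=-\lim_{T\to\infty}T^{-1}\log|\widehat G_0(T,P)|$ exists. It extends holomorphically to $|\mathrm{Im}\,P_j|<1$. The group velocity $v=\nabla E$ satisfies*
$$v_j(P)=2c\kappa\sin P_j\,\big(1+O(\kappa)\big),$$
*where $c$ lies between two positive constants depending only on $\alpha$ and $N$.*

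**($\mathscr I$2)** *For all real $P$ and $|u|\le\frac12$, there is $Z=Z(P,u)>0$ such that*
$$\widehat G_u(T,P)=Z\,e^{-E(P)T}\,T^{-\beta(u,v(P))}\,\big(1+o(1)\big)\qquad(T\to\infty).$$

**($\mathscr I$3)** *The support of $\mu_{P,u}$ begins at $E(P)$. With $\beta=\beta(u,v(P))$,*
$$\mu_{P,u}\big([E(P),E(P)+\epsilon]\big)\sim\frac{Ze^{-E(P)}}{\Gamma(1+\beta)}\,\epsilon^{\beta}\qquad(\epsilon\to0).$$
*In particular, $\mu_{P,u}$ has an atom at $E(P)$ if and only if $u=\nabla E(P)$.*

### A. Remark about infrared representations

The undressed electron has no pole on its mass shell, except at the four momenta $P\in\{0,\pi\}^2$. The atom at $u=\nabla E(P)$ is the counterpart of the ground state of the Bogoliubov-transformed Hamiltonian in [10]. Our statements concern the measures $\mu_{P,u}$; we do not analyze the entire charged sector.

The exponent contains $\alpha$ itself, because a gapped planar sea does not screen at large distances. The sea enters through $E$ and $Z$.

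## IV. PROOF OF ($\mathscr I$1) IN THE MAIN THEOREM

Constants $C$ depend only on $\alpha$ and $N$, unless stated otherwise. The constant $C_0$ is absolute.

### A. Decomposition of the electron line

For a path $\pi$, let $\Gamma(\pi)$ be the ordered product of the matrices $1+\tau_\nu$ along it. For $12\kappa<1$,
$$D_A^{-1}(z',z)=\sum_{\pi:z\to z'}\kappa^{|\pi|}\Gamma(\pi)e^{iA(\pi)},\qquad |\det D_{A,\Lambda}|^{2N}=\exp\sum_{\ell\subset\Lambda}c(\ell)e^{iA(\ell)} .$$
The second sum runs over rooted loops, which we call *sea loops*, and
$$c(\ell)=-2N\kappa^{|\ell|}\,\mathrm{Re}\,\mathrm{tr}\,\Gamma(\ell)/|\ell|.$$
Since $\tau_2\tau_\nu\tau_2=-\tau_\nu^{\,t}$, the trace is unchanged when $\ell$ is reversed.

Let $\pi$ run from $0$ to $(T,x)$. Let $n_t$ be the number of its steps starting at time $t$. Times below $0$ are counted as $0$, and times above $T$ as $T$.

- A time $t\in[0,T-1]$ is *regular* if $\pi$ crosses between $t$ and $t+1$ exactly once, and $n_s+\dots+n_t\le2(t-s+1)$ for all $0\le s\le t$.
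- A regular time is *good* if $n_{t+1}+\dots+n_T\le2(T-1-t)$.

If a good time exists, cut $\pi$ after each regular crossing, up to the last good time. This produces an initial piece, bulk pieces, and a possibly empty terminal piece. Each piece occupies an interval of times in $[0,T-1]$.

After a regular time, the conditions above involve only the later part of the path. The pieces can therefore be chosen independently. Since $1+\tau_0$ has rank one, the factor $(\uparrow,\Gamma(\pi)\uparrow)$ is a product over the pieces. A piece is *trivial* if it is a single forward step.

**Lemma IV.1.** *A non-trivial piece of duration $d\geq1$ and length $n$ satisfies $d/2\le n-d\le d$. A path without a good time has length at least $2T$.*

*Proof.* The bound $n\le2d$ is part of the definitions. An irregular time $t$ is the right end of an interval $[s,t]$, inside its piece, with $n_s+\dots+n_t\ge2(t-s+1)$. Choosing such intervals successively from the right gives $n\ge2d-1$ for initial and bulk pieces. Non-triviality gives $n\geq d+1$.

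If a terminal piece contains no regular time, the same argument gives $n\ge2d$. Otherwise its first regular time is not good, and the remaining steps again give $n\ge2d$. This also applies to a path without good times. ∎

For each non-trivial piece, choose steps $\Delta_t\in\{0,\pm e_1,\pm e_2\}$, for $t$ in its interval, adding up to its displacement $\delta$. Put $\Delta_t=0$ at all other times, $x_0=0$, and $x_{t+1}=x_t+\Delta_t$. Let $j_t$ be the path
$$(t,x_t)\to(t,x_{t+1})\to(t+1,x_{t+1}).$$
A piece differs from the sum of its $j_t$'s by a loop $\ell$ of length at most $4d$. For a small $\eta>0$, write
$$e^{iA(\ell)}=\eta^{-d}\Big[\exp\sum_{p\ge1}\frac{(-1)^{p+1}\eta^{pd}}{p}\,e^{iA(p\ell)}-1\Big].\tag{IV.1}$$

A *polymer* $\gamma$ is a non-trivial piece, placed on an interval $I_\gamma\subset\mathbb Z$, together with a choice of one of the two terms in (IV.1). We call it *marked* if the first term is chosen. Put $|\gamma|=|I_\gamma|=d$. Its activity is
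$$z_\gamma=\pm\,\eta^{-d}\,\kappa^n(2\kappa)^{-d}\,(\uparrow,\Gamma\uparrow)\,e^{-iP\delta},\qquad |z_\gamma|\le\big(3\sqrt{2\kappa}/\eta\big)^{d}\quad\text{for }|\mathrm{Im}P_j|<1 .$$
For given $T$, we set $z_\gamma=0$ if $\gamma$ cannot occur at its position. A *configuration* $B$ is a finite set of polymers with disjoint intervals.

We introduce sources $U_t$, for $-1\le t\le T$, with linear parts
$$\Phi_{-1}=\Phi^u(0,0),\qquad \Phi_t=iA(j_t)\quad(0\le t<T),\qquad \Phi_T=\overline{\Phi^u(T,x_T)} .$$
Here $U_t=\Phi_t$, plus the exponent in (IV.1) if a marked polymer starts at $t$. Let $e^{W(B)}$ be the limit of $\langle\exp\sum_tU_t\rangle_\Lambda$, normalized as in (II.3).

By the Schwarz inequality, the normalized gauge field average of any path has modulus at most one. Thus, for real $P$,
$$\widehat G_u(T,P)=(2\kappa)^T\,\Xi_T+O\big((12\kappa)^{2T}\big),\qquad \Xi_T=\sum_B e^{W(B)}\prod_{\gamma\in B}z_\gamma.\tag{IV.2}$$

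### B. A norm on functions of the line

If $S$ is disjoint from $B$ and $B\cup S$ is a configuration, let
$$\partial_Sf(B)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}f(B\cup S').$$
With $r^S=\prod_{\gamma\in S}r^{|\gamma|}$, define
$$\|f\|=\sup_B\sum_Sr^S\,|\partial_Sf(B)|,\qquad\rho=\sum_{I_\gamma\ni0}r^{|\gamma|}.$$
The number of polymers of duration $d$ containing $0$ grows at most exponentially. We can thus fix an absolute $r>0$ for which $\rho$ is as small as needed below.

The Leibniz rule
$$\partial_S(fh)(B)=\sum_{S'\subset S}\partial_{S'}f(B)\,\partial_{S\setminus S'}h(B\cup S')$$
shows that the norm is submultiplicative.

To *freeze* a set $O\subset\mathbb Z$ means to fix the polymers meeting $O$ and to regard $f$ as a function of the others. Then $\|f\|$ is at most $e^{2\rho|O|}$ times the supremum of the frozen norms.

We say that $f$ is *localized* in $I$ if it depends only on polymers meeting $I$. A function $w\ge0$ on $\mathbb Z$ is a *load* for $f$ if
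$$\|\partial_\gamma f\|\le\sum_{t\in I_\gamma}w(t)\quad\text{for all }\gamma .$$
Here the norm is taken over configurations compatible with $\gamma$. If $f$ is localized in $I$, then $2\|f\|\mathbf 1_I$ is a load.

**Lemma IV.2.** *Let $X=\sum_{t\in I}\Delta_t$, where $I$ is any set of at most $n$ times. Suppose that all $m$-fold unit differences of $F$ satisfy $|\nabla^mF(x)|\le M\,m!\,(C_0/n)^m$ for $|x|_1\le|I|$. Then $\|F(X)\|\le2M$, and $4C_0Mn^{-1}\mathbf 1_I$ is a load. The second assertion uses only $m\ge1$.*

*Proof.* Telescoping gives
$$|\partial_SF(X)|\le\sup|\nabla^{|S|}F|\prod_{\gamma\in S}|I_\gamma\cap I|.$$
Also $\sum_\gamma r^{|\gamma|}|I_\gamma\cap I|\le\rho n$. Hence $\|F(X)\|\le M\sum_m(C_0\rho)^m\le2M$. For the load, apply the same computation to $\nabla F$. ∎

### C. Key ingredients

The first ingredient controls the Dirac sea. It is proven in Appendix B.

**Proposition IV.3.** *For $\eta$ and $\kappa$ sufficiently small,*
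$$W=\mathrm{const}+\sum_{-1\le a\le b\le T}W_{ab},\qquad W_{ab}=W^0_{ab}+V_{ab}.$$
*The pairs $(-1,-1)$ and $(T,T)$ are omitted, and the constant is independent of $T$ and $B$. In the limit $\sigma\to0$,*
$$W^0_{aa}=\tfrac12\mathbb E\Phi_a^2,\qquad W^0_{ab}=\mathbb E\Phi_a\Phi_b\quad(a<b),$$
*except that $\mathbb E|\Phi_{-1}|^2$ is subtracted from $W^0_{-1,T}$. Each $V_{ab}$ is localized in $[a,b]$. If $e\in\{0,1,2\}$ of the indices $a,b$ belong to $\{-1,T\}$, then*
$$\|V_{ab}\|\le C\,|b-a|_+^{-11/4+e}.$$
*Up to time translation, $W_{ab}$ depends only on $b-a$ and on which indices are ends. For $u=0$, the end terms vanish, and $W(B)$ is real if no polymer of $B$ is marked.*

The Gaussian terms are explicit. For a bulk term with $n\ge1$, (II.1) gives
$$W^0_{0n}=-4\pi\alpha\int\bar dk\;e^{ikX}\,\zeta_0^*\Pi\zeta_n\,\frac{e^{-\omega n}}{2\sinh\omega},\qquad X=\sum_{0<t<n}\Delta_t .\tag{IV.3}$$
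Here $\zeta_t=\Delta_t+O(|k|)$ depends only on $\Delta_t$ and $k$. In an end term, $\widehat J$ or its conjugate replaces one or both factors $i\zeta$.

Since $\omega\ge c_0|k|$ for some $c_0>0$, Lemma IV.2 applies after freezing the endpoints. It gives the following bounds.

- The bulk term $W^0_{0n}$ has norm $O(n^{-2})$ and load $Cn^{-2}(\mathbf 1_{\{0,n\}}+n^{-1}\mathbf 1_{[0,n]})$.
- The left end term $W^0_{-1,n}$ has load $C|n|_+^{-1}(\mathbf 1_{\{n\}}+|n|_+^{-1}\mathbf 1_{[0,n]})$, and similarly at the right end.
- The term $W^0_{-1,T}$ has load $CT^{-1}\mathbf 1_{[0,T-1]}$.

Thus each term $f=W_{ab}$, with $I_f=[a,b]$, has a load $w_f$ supported in $I_f$ such that
$$\sum_f|I_f|^{1/2}\,w_f(t)\le M\quad\text{for all }t.\tag{IV.4}$$
The constant $M$ is independent of $T$ and $\kappa$. The bulk terms with $b-a=n$ have total load at most $C|n|_+^{-7/4}$ at each time.

The second ingredient treats sums such as $\Xi_T$. A *system* consists of finitely many non-zero activities $|z_\gamma|\le\varepsilon^{|\gamma|}$ and a finite sum $W=\sum f$ of localized terms obeying (IV.4). It has *range* $n\le\infty$ if all $|I_f|\le n$. A function $\varphi>0$ on $\mathbb Z$ is *$n$-slow* if
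$$\varphi(s)\le|s-t|_+^{1/2}\,(1+|s-t|/n)^2\,\varphi(t)\quad\text{for all }s,t .$$

**Proposition IV.4.** *Given $M$, there is $\varepsilon>0$ such that every system has a non-zero partition function, and its normalized complex expectation satisfies the following.*

1. *$|\langle f\rangle|\le\|f\|$ and $|\langle\Delta_t\rangle|\le\rho$.*
2. *Consider two systems of range $n$ and an $n$-slow $\varphi$. Suppose that for each $\gamma$, either $\max_{I_\gamma}\varphi\ge1$, or else $z_\gamma=z'_\gamma$ and $\|\partial_\gamma(W-W')\|\le\sum_{I_\gamma}\varphi$. Then*
$$|\langle f\rangle-\langle f\rangle'|\le C\sum_tw_f(t)\varphi(t).$$
3. *If $h$ is a finite sum of terms of range $n$ with total load at most $\varphi$, the same bound holds for $|\langle fh\rangle-\langle f\rangle\langle h\rangle|$.*

The proof is in Appendix C. We choose the parameters in the order $r$, $\eta$, $M$, $\varepsilon$, $\kappa_0$.

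### D. Construction of the mass shell

**Step (1): Interpolation.** Call $n_f=b-a$ the order of $f=W_{ab}$. Let $\langle\cdot\rangle_T^\lambda$ refer to the interaction $\sum_f\min\{1,(\lambda-n_f)_+\}f$. Then
$$\log\Xi_T=\mathrm{const}+\log\Xi_T^0+\sum_f\int_{n_f}^{n_f+1}\langle f\rangle_T^\lambda\,d\lambda .\tag{IV.5}$$
Here $\Xi^0_T$ is a pure hard-core polymer partition function. Its convergent cluster expansion [25] gives $\log\Xi^0_T=a(P)T+\mathrm{const}+o(1)$, with $a$ holomorphic.

Now keep only bulk polymers and bulk terms, on $[-T',T']$. By Proposition IV.4, local expectations converge as $T'\to\infty$. The limit $\langle\cdot\rangle^\lambda$ is translation invariant and holomorphic in $P$.

Let $\delta_t=\mathrm{dist}(t,\mathbb Z\setminus[1,T-2])$ and $\lambda\le n+1$. By (IV.4), we can compare $\langle\cdot\rangle^\lambda_T$ with $\langle\cdot\rangle^\lambda$ using
$$\varphi(t)=C\,|\delta_t|_+^{-1/2}\big(1+\delta_t/|n|_+\big)^{-2}.\tag{IV.6}$$

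**Step (2): The bulk terms.** Put
$$e_n(P)=\int_n^{n+1}\langle W_{0n}\rangle^\lambda d\lambda=O(|n|_+^{-2}).$$
In (IV.5), replace each of the $T-n$ bulk terms of order $n$ by $e_n$. The total error at order $n$ is at most
$$C|n|_+^{-7/4}\sum_{t=0}^{T-1}\varphi(t)\le C|n|_+^{-5/4}.$$

For fixed $n$, this error converges as $T\to\infty$. Indeed, the terms far from both ends contribute little, by (IV.6). Each term at a fixed distance from one end converges, by comparing two values of $T$.

By dominated convergence, the bulk terms contribute
$$\sum_{n<T}(T-n)e_n+\mathrm{const}+o(1).\tag{IV.7}$$
Define
$$E(P)=-\log2\kappa-a(P)-\sum_{n\ge0}e_n(P).$$
This function is holomorphic. For $u=0$,
$$\log\Xi_T=-(E+\log2\kappa)T+O(\log T),$$
uniformly in the strip. Since $|E+\log2\kappa|\le C$, the remainder in (IV.2) is exponentially smaller than the main term if $\kappa$ is small.

Differentiating in $P$, and using Proposition IV.4 with range $\infty$, we obtain
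$$\langle\Delta_0\rangle^\infty=\lim_{T\to\infty}T^{-1}\langle x_T\rangle_T^\infty=-iv(P).\tag{IV.8}$$

**Step (3): The dispersion relation.** Replace $\kappa$ in the activities, but not in the sea, by a complex variable $\kappa'$. Then $E+\log2\kappa'$ is holomorphic and bounded in a disc independent of $\kappa$.

The zeroth order in $\kappa'$ comes from the straight path and is real. The first order comes from paths with one spatial step. The average of such a path, divided by that of the straight path, equals $\exp\partial_\gamma W(\emptyset)$ for an unmarked polymer of duration one. This ratio lies in $[e^{-M},e^M]$. By rotation symmetry, it is independent of the direction of the step. Hence
$$E(P)=E_0-2c\kappa(\cos P_1+\cos P_2)+O(\kappa^2),\qquad E_0\in\mathbb R,\quad e^{-M}\le c\le e^M .$$

For real $P$, $\widehat G_0(T,P)$ is real, and $\widehat G_0(T+1,P)/\widehat G_0(T,P)\to e^{-E}$ by (IV.7). Thus $E$ is real.

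A reflection of $x_2$ complex conjugates $G_0$, and rotations by $\pi/2$ preserve it. So $E$ is even in each $P_j$. By periodicity and Cauchy's estimate, the $P_j$-derivative of the remainder is $O(\kappa^2|\sin P_j|)$. This proves ($\mathscr I$1). ∎

## V. PROOF OF STATEMENTS ($\mathscr I$2) AND ($\mathscr I$3) IN THE MAIN THEOREM

Let $P$ be real. We first show that soft photons see the line as moving with the imaginary velocity $-iv$.

**Lemma V.1.** *Let $\lambda\ge n$ and $X=\sum_{0<t<n}\Delta_t$. Let $\zeta,\zeta'$ be functions of $\Delta_0,\Delta_n$, respectively, bounded by one. Then*
$$\langle\zeta e^{ikX}\zeta'\rangle^\lambda=\langle\zeta\rangle^\lambda\langle\zeta'\rangle^\lambda\,e^{nk\cdot v}+O\Big(\big(|k|n^{1/2}+n^{-1/2}\big)e^{3\rho|k|n}\Big).$$
*The term $n^{-1/2}$ is absent if $\zeta=\zeta'=1$. Moreover, $\langle\Delta_0\rangle^\lambda=-iv+O(n^{-1/2})$.*

*Proof.* The terms of order at least $n$ have total load at most $Mn^{-1/2}$. The last assertion thus follows from (IV.8) and Proposition IV.4 with constant $\varphi$.

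For $0\le\xi\le1$, the function $e^{i\xi kX}$ has norm at most $e^{\rho|k|n}$ and load $|k|e^{\rho|k|n}\mathbf 1_{(0,n)}$. The covariance bound with constant $\varphi$ gives
$$\frac{d}{d\xi}\langle e^{i\xi kX}\rangle^\lambda=ik\cdot\langle X\rangle^\lambda\,\langle e^{i\xi kX}\rangle^\lambda+O\big(k^2n\,e^{\rho|k|n}\big).$$
Integration proves the case $\zeta=\zeta'=1$. To factor out $\zeta$ and $\zeta'$, use the covariance bound with $\varphi=C|t|_+^{-1/2}$ and $\varphi=C|t-n|_+^{-1/2}$. ∎

We now evaluate the three kinds of terms in (IV.5). Since $\rho$ is small, the damping $e^{-\omega n}$ dominates the exponential factors in Lemma V.1, and $k$ is effectively of order $1/n$.

**Bulk terms.** Insert Lemma V.1 into (IV.3), and use $\|V_{0n}\|=O(n^{-11/4})$. With $\hat k=k/|k|$, this gives
$$
\begin{aligned}
e_n&=4\pi\alpha\int_{\mathbb R^3}\frac{d^3k}{(2\pi)^3}\,\frac{|v|^2-(\hat k\cdot v)^2}{2|k|}\,e^{-n(|k|-k\cdot v)}+O(n^{-5/2})\\
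&=\frac{\mathcal B(v,v)}{n^2}+O(n^{-5/2}).
\end{aligned}
$$
Thus (IV.7) equals $T\sum_ne_n-\mathcal B(v,v)\log T+\mathrm{const}+o(1)$.

**Terms containing one end.** The same calculation, with one factor $\widehat J$, gives
$$\langle W^0_{-1,n}\rangle^\lambda=\frac{\mathcal B(u,v)}{n}+O(n^{-3/2}).$$
By (IV.6) and the load of this term, passing to $\langle\cdot\rangle_T^\lambda$ changes it by
$$O\big(n^{-3/2}+n^{-1}(T-n)^{-1/2}\big).$$
The sum of these errors over $n>T/2$ tends to zero. For $n\le T/2$ they are bounded by a summable sequence, and each term converges as $T\to\infty$. The terms $V_{-1,n}$ are absolutely summable, and each of them converges as well.

The right end is treated identically. Together, the two ends contribute $2\mathcal B(u,v)\log T+\mathrm{const}+o(1)$.

**The term containing both ends.** We have $\|V_{-1,T}\|\to0$, and
$$W^0_{-1,T}=4\pi\alpha\int\bar dk\,\frac{|\widehat J|^2}{2\sinh\omega}\Big[(e^{-\omega T}-1)+e^{-\omega T}(e^{ikx_T}-1)\Big].$$
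The first summand is $-\mathcal B(u,u)\log T+\mathrm{const}+o(1)$.

For the second, passing from $\langle\cdot\rangle^\lambda_T$ to $\langle\cdot\rangle^\lambda$ costs $O(T^{-1/2})$. Lemma V.1 then replaces $e^{ikx_T}$ by $e^{Tk\cdot v}$, with another error $O(T^{-1/2})$. The resulting integral converges after rescaling $k$ by $T$.

Since $\beta(u,v)=\mathcal B(v,v)-2\mathcal B(u,v)+\mathcal B(u,u)$, we conclude that
$$\log\Xi_T=-(E+\log2\kappa)T-\beta(u,v)\log T+\mathrm{const}+o(1).$$
By (IV.2), this proves ($\mathscr I$2) with $Z\ne0$. Positivity of $Z$ follows from (II.4).

By (II.4) and ($\mathscr I$2), $\mu_{P,u}$ has no mass below $E(P)$, and
$$\int e^{-s(\lambda-E)}\,d\mu_{P,u}(\lambda)\sim Ze^{-E}s^{-\beta}.$$
This holds first for even integers $s\to\infty$, and then for real $s$ by monotonicity. Karamata's theorem [26] states that a positive measure on $[0,\infty)$ with Laplace transform asymptotic to $Cs^{-\beta}$, $\beta\ge0$, gives $[0,\epsilon]$ a mass asymptotic to $C\epsilon^\beta/\Gamma(1+\beta)$. This proves ($\mathscr I$3). ∎

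## APPENDIX

### A. Kernel estimates

Write $z=(z_0,z_1,z_2,z_3)$. Set $Y(z)=|z_0|_+^{-1}|z|_+^{-2}$ for a bulk source, and $Y(z)=|z|_+^{-15/8}$ for an end source.

**Lemma A.1.** *The following bounds hold uniformly in $\sigma$.*

1. *$|\nabla^mg(z)|\le C_0^{m+1}m!\,|z|_+^{-2-m}$.*
2. *If a plaquette $p$ is at position $z$ relative to the source $t$, then $\mathbb E\Phi_tA(\partial p)=\mathsf k(z)$, where*
$$|\nabla^m\mathsf k(z)|\le C\,m!\,(C_0/|z_0|_+)^m\,Y(z).$$
3. *$\sum_t|\mathbb E\Phi_tA(b)|\le C$ for every link $b$.*

*Proof.* (1) We use $g(z)\le C_0|z|_+^{-2}$ and the estimate $|\nabla f|\le C_0R^{-1}\sup|f|$ for functions harmonic on a lattice ball of radius $R$ [27]. If $m$ is less than a small multiple of $|z|$, iterate this estimate on $m$ nested balls. Otherwise use $|\nabla^mg|\le2^m\sup g$. We enlarge $C_0$ when necessary.

(2) Close $j_t$ by adding the Coulomb fluxes of its two endpoints in their respective time slices. These are spatial gradients, so they do not couple to $A$. They are $O(|y|_+^{-2})$, have opposite signs, and are translates of each other by a bounded vector. Apply (II.2) and sum by parts. The claim follows from (1) and
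$$\sum_{y\in\mathbb Z^3}|y|_+^{-2}\,|z-(0,y)|_+^{-4}\le C\,|z_0|_+^{-1}|z|_+^{-2}.$$
The same proof applies to a single link.

The current $J$ is conserved. Its $m$-th Fourier derivatives are $O(|k|^{-1-m})$, so $|J(y)|\le C|y|_+^{-2}$. Its convolution with $|z|_+^{-3}$ is $O(|z|_+^{-2}\log(2+|z|))$.

(3) By (II.1), link covariances are $O(|t-s|_+^{-2})$. The end sources contribute at most $C\int\bar dk\,|k|^{-2}$. ∎

Let $Y_a(t,y)=Y(t-a,y)$, with the choice of $Y$ appropriate to source $a$, and $(t,y)\in\mathbb Z\times\mathbb Z^2$. Splitting the sums according to the nearest singularity gives
$$Y_a*|\cdot|_+^{-4}\le CY_a,\qquad\sum_{t,y}Y_aY_b\le C|b-a|_+^{-11/4+e},\tag{A.1}$$
with $e$ as in Proposition IV.3. For example, for two bulk sources at distance $n$, the second sum is at most
$$C\sum_s\frac{\log(2+|s|+n)}{|s|_+\,|s-n|_+\,(|s|_++n)^2}\le C\,\frac{\log^2(2+n)}{|n|_+^{3}}.$$
The first inequality in (A.1) uses the summability of $|z|_+^{-4}$ over $\mathbb Z^3$. This is where planarity enters.

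### B. Proof of Proposition IV.3

We treat sea loops and the loops $p\ell$ of (IV.1) together. Label a loop by its shape and by $(t,y)$, where its root is $(t,x_t+y)$. Let $L$ be its length; for a loop from (IV.1), take $L=4dp$. Its flux is a sum over at most $L^2$ plaquettes, at times within $L/2$ of $t$.

Let $\mathcal M_t$ be the set of loops from a marked polymer starting at $t$. They have $y=0$. We denote all coefficients by $c(\ell)$. For any fixed $K$,
$$\sum_{\rm shapes}\ \sup_{t,y,B}|c(\ell)|\,K^L\longrightarrow0\qquad\text{as }\eta,\kappa\to0.\tag{A.2}$$

Multiply each source $U_t$ by $\theta_t$. Let $c_\theta$ be the resulting loop coefficients, and put
$$\Phi_\theta=\sum_t\theta_t\Phi_t,\qquad h_t(\ell)=\mathbb E\Phi_tA(\ell).$$

**Step (1): A complex Langevin equation.** Fix $B$, and let $|\theta_t|<2$. Let $\mathcal Z_s$, $s\in\mathbb R$, be the Gaussian field on links with independent components and covariance $4\pi\alpha\,e^{-|s-s'|}g$. Consider
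$$X_s(\ell)=\mathcal Z_s(\ell)+\sum_t\theta_th_t(\ell)+i\int_0^\infty ds'\,e^{-s'}\sum_{\ell'}Q(\ell,\ell')\,c_\theta(\ell')\,e^{iX_{s-s'}(\ell')}.\tag{A.3}$$
We allow any subset of the sources, and any subset of the loops whose sea part is closed under reversal.

Lemma A.1 gives
$$\sum_t|h_t(\ell)|\le\min\{CL,\ C^L|y|_+^{-1}\},\qquad |Q(\ell,\ell')|\le C^{L+L'}|(t-t',y-y')|_+^{-4}.$$
For a fixed shape of $\ell'$, it also gives
$$\sum_{t',y'}|Q|\le CL^2L'^2,\qquad\sum_{t',y'}|Q|\,|y'|_+^{-1}\le C^{L'}L .$$
For the last bound, write $\ell$ as a sum of links and $\ell'$ as a sum of plaquettes. The kernel then decays with power three, and $\sum_{y'\in\mathbb Z^2}|y'-y''|_+^{-2}|y'|_+^{-1}\le C$ for every $y''$.

Solve (A.3) by iteration, starting from its first two terms. A sea loop and its reverse combine into a real multiple of $\sin X$, and
$$|\mathrm{Im}\sin X|\le|\mathrm{Im}X|\,e^{|\mathrm{Im}X|}.$$
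The other loops have $y'=0$. By (A.2) and induction, all iterates therefore satisfy
$$|\mathrm{Im}X_s(\ell)|\le\min\{C_1L,\ C_1^L|y|_+^{-1}\}\tag{A.4}$$
for a suitable $C_1$. On this set, the iteration is a contraction in the norm $\sup_{s,\ell}|X_s(\ell)|/L^2$.

Let $\Lambda$ be finite and $U=\sum\theta_tU_t$. We claim that
$$\langle e^{iA(\ell)}e^U\rangle_\Lambda=\langle e^U\rangle_\Lambda\;\mathbb E\,e^{iX_0(\ell)}.\tag{A.5}$$
If $U$ is real, (A.3) is the integrated form of a finite-dimensional Langevin equation for the measure $\langle\,\cdot\;e^U\rangle_\Lambda$. Its stationary solution solves (A.3), and uniqueness gives (A.5).

In general, use $\mathrm{Re}\,U+\xi\,\mathrm{Im}\,U$ with $|\xi|<2$. The preceding estimates hold with adjusted constants. Both sides of (A.5) are holomorphic in $\xi$ and agree for real $\xi$, hence also at $\xi=i$.

Gaussian integration by parts now gives
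$$\partial_{\theta_a}\langle e^U\rangle_\Lambda=\langle e^U\rangle_\Lambda\Big(\mathbb E\Phi_a\Phi_\theta+\sum_\ell\big[ih_a(\ell)c_\theta(\ell)+\mathbf 1_{\mathcal M_a}c(\ell)\big]\,\mathbb Ee^{iX_0(\ell)}\Big).\tag{A.6}$$
Thus $\langle e^U\rangle_\Lambda$ never vanishes. Put
$$\Omega(\theta)=\log\langle e^U\rangle_\Lambda-\tfrac12\mathbb E\Phi_\theta^2.$$

**Step (2): Norms for random functions.** We must estimate (A.6) as a function of $B$. Consider functions $f(B,\mathcal Z,y)$, where $y\in\mathbb Z^2$ is a parameter.

Let $O\subset\mathbb Z$ be finite, with connected components $O_j$. Let $\mathcal Z^j$ be the restriction of $\mathcal Z$ to links starting at times in $O_j$, for all $s$, with its spatial origin moved to $x_{\min O_j}(B)$.

Define $N_O(f)$ as the infimum of all $M'$ with the following property. For each $y$ and each freezing of $O$, one can write
$$f=\int d\nu(\xi)\,F_\xi(B)\prod_j\mathfrak g_{\xi,j}(\mathcal Z^j),\qquad|\mathfrak g_{\xi,j}|\le1,\qquad\int\|F_\xi\|\,d\nu\le M' .$$
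The quantity $N_O$ is submultiplicative and decreases when $O$ grows. Set
$$\|f\|_O=\inf\Big\{\sum_{O'\supset O}4^{|O'\setminus O|}N_{O'}(f_{O'})\ :\ f=\sum_{O'}f_{O'}\Big\}.$$
This norm is submultiplicative, and subadditive under sums and integrals. For $O\subset O'$,
$$\|f\|_{O'}\le\|f\|_O\le4^{|O'\setminus O|}\|f\|_{O'}.$$
If a kernel $k(B;y,y')$ satisfies $\sum_{y'}\|k\|\le M'$ for every $y$ and every freezing of $O$, then
$$\Big\|\sum_{y'}k(y,y')f(y')\Big\|_O\le M'\|f\|_O.\tag{A.7}$$

The essential property is that, for every $y$,
$$\|\mathbb Ef\|\le\|f\|_\emptyset.\tag{A.8}$$

To prove it, regard $\mathcal Z$ as a Markov chain in $t$. On the Fock space of a time slice, its transition operator is $e^{-H_f}$, with $H_f=d\Gamma(\omega)$. Translations are generated by $P_f=d\Gamma(k)$, and $|P_f|\le C_0H_f$.

After freezing $O$, the expectation $\mathbb E\prod_j\mathfrak g_j$ is a vacuum matrix element of a product of operators. Each component of $O$ contributes a fixed contraction. Each gap of $n$ sites contributes
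$$e^{-(n+1)H_f}\,e^{\pm iP_f\cdot\sum_{\rm gap}\Delta_t}.$$
Every unfrozen polymer lies in one gap or has no effect. An $m$-fold unit difference of the gap operator has norm at most
$$\sup_{\lambda\ge0}(C_0\lambda)^me^{-n\lambda}\le m!\,(C_0/n)^m.$$
As in Lemma IV.2, each gap costs a factor at most two. Unfreezing costs $e^{2\rho|O|}\le2^{|O|}$. Hence $\|\mathbb Ef\|\le4^{|O|}N_O(f)$, which proves (A.8).

**Step (3): Localization.** Take $\Lambda=\mathbb L$ and $0\le\theta_t\le1$, with $\theta$ supported in $[a,b]$. By translation invariance, we may set $\Delta_t=0$ outside $[a,b]$. We prove that
$$\|e^{iX_s(\ell)}\|_\emptyset\le K^L\tag{A.9}$$
for a constant $K$. Here $t$ and the shape are fixed, and $y$ is the parameter. The estimates are proven for the iterates of (A.3). This suffices, since $\|\cdot\|$ is lower semicontinuous under pointwise limits.

For an interval $O$, put $R_t=\mathrm{dist}(t,\mathbb Z\setminus O)$. Call $\ell$ *interior* if $O_\ell:=[t-L,t+L]\subset O$. Let $X^O$ solve (A.3) with only the interior loops and the sources in $O$.

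Once $O$ is frozen, $X^O(\ell)$ depends only on $y$ and the translated field in $O$. So (A.4) gives $\|e^{iX^O(\ell)}\|_O\le e^{C_1L}$.

We claim that, for all $O$ and all interior $\ell$,
$$\|X_s(\ell)-X^O_s(\ell)\|_O\le2C_2L^2/R_t.\tag{A.10}$$

First consider the sources outside $O$. Every plaquette of $\ell$ is at time distance at least $R_t/2$ from them. The number of unfrozen times between a source and a plaquette is at most their time distance, up to one. Lemmas IV.2 and A.1 therefore bound the contribution of these sources by $C_2L^2/R_t$. This defines $C_2$ and starts the induction.

Suppose that (A.10) holds for one iterate. Taking $O=O_\ell$ gives (A.9) for that iterate. It also follows, after enlarging $K$, that
$$\big\|e^{iX(\ell')}-\mathbf 1_{\{\ell'\text{ interior}\}}\,e^{iX^O(\ell')}\big\|_O\le\frac{K^{L'}}{1+R_{t'}}.$$
For interior loops this uses (A.10). For the others it uses (A.9) and $R_{t'}\le L'$.

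Now fix $t'$ and the shape of $\ell'$, and freeze $O\cup O_{\ell'}$. For plaquettes $p$ of $\ell$ and $p'$ of $\ell'$, at most $|t_p-t_{p'}|$ unfrozen times separate them. Lemmas IV.2 and A.1 give
$$\sum_{y'}\|Q(\ell,\ell')\|\le C\sum_{p,p'}|t_p-t_{p'}|_+^{-2}.$$
Moreover,
$$\sum_{t'}|t_p-t'|_+^{-2}\,(1+R_{t'})^{-1}\le C/R_t .$$
By (A.7), the loop term in the next iterate of $X-X^O$ has norm at most
$$\frac{CL^2}{R_t}\sum_{\text{shapes of }\ell'}\sup|c(\ell')|\,(CK)^{L'}.$$
By (A.2), this is at most $C_2L^2/R_t$. This closes the induction and proves (A.9).

**Step (4): Decay of the interaction.** Now keep $y$ and $y'$ fixed. Freezing the loop intervals and using Lemmas IV.2 and A.1, we get
$$\|h_a(\ell)\|_\emptyset\le C^LY_a(t,y),\qquad\|Q(\ell,\ell')\|_\emptyset\le C^{L+L'}|(t-t',y-y')|_+^{-4}.$$
Differentiating (A.3) gives
$$\partial_{\theta_b}X=h_b+i\int ds'\,e^{-s'}\sum_{\ell'}Q\,e^{iX}\big(\mathbf 1_{\mathcal M_b}c+ic_\theta\,\partial_{\theta_b}X\big).$$
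Iteration, with (A.1), (A.2) and (A.9), yields
$$\|\partial_{\theta_b}X(\ell)\|_\emptyset\le C^LY_b(t,y).$$
Differentiate (A.6) once more and apply (A.8). The result is
$$\|\partial_{\theta_a}\partial_{\theta_b}\Omega\|\le C\sum_{t,y}Y_aY_b\le C|b-a|_+^{-11/4+e}.\tag{A.11}$$
At $\theta=0$, the sea contribution to (A.6) vanishes by the symmetry $A\mapsto-A$. Hence $\|\partial_{\theta_a}\Omega(0)\|\le C$.

For fixed $B$, the same bounds hold for absolute values, uniformly in $\Lambda$ and $\sigma$. Each iterate and its derivative converge by dominated convergence. The contraction in Step (1) is uniform for complex $\theta$. Thus $\Omega$ converges as $\Lambda\uparrow\mathbb L$ and then $\sigma\to0$, and the limit is translation invariant.

Let $\Omega_{ab}=\Omega(\mathbf 1_{[a,b]})$, with $\Omega_{ab}=0$ for $a>b$. Define
$$V_{ab}=\Omega_{ab}-\Omega_{a+1,b}-\Omega_{a,b-1}+\Omega_{a+1,b-1}.$$
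These terms sum to $\Omega_{-1,T}$. For $a<b$, $V_{ab}$ is the integral of $\partial_{\theta_a}\partial_{\theta_b}\Omega$ over the unit square. For $a=b$, use Taylor's formula. Thus (A.11) gives the required bounds.

The same argument, for the source $2\,\mathrm{Re}\,\Phi^u$, shows that the logarithm of the denominator in (II.3) is $\mathrm{Re}\,\mathbb E\Phi_{-1}^2+\mathbb E|\Phi_{-1}|^2$ plus a convergent constant. The first term cancels the Gaussian self-interactions of the two ends. The second is the subtraction in $W^0_{-1,T}$.

The assertion on reality follows from $A\mapsto-A$. This proves Proposition IV.3. ∎

**Existence of (II.3).** Let $\pi$ be any path from $0$ to $(T,x)$. For small $|\xi|$, the scalar estimates of Steps (1) and (4) apply to the source
$$\xi A(\pi)+\Phi^u(0,0)+\overline{\Phi^u(T,x)}.$$
One uses fixed spatial coordinates and replaces the weight $|y|_+^{-1}$ by $|y|_+^{-1}+|y-x|_+^{-1}$.

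The normalized average therefore converges for small $\xi$, to a translation invariant limit. By the Schwarz inequality and the same estimates for real sources, it is uniformly bounded in a strip about the imaginary axis. Vitali's theorem gives convergence at $\xi=i$. The sum over paths then converges by dominated convergence.

### C. Proof of Proposition IV.4

Put $\rho_\gamma=(r/3)^{|\gamma|}$ and $\rho^S=\prod_{\gamma\in S}\rho_\gamma$. Let $\|\cdot\|_*$ be the norm with these smaller weights. For $\gamma\notin B$, define
$$R_\gamma(B)=\mathbf 1_{\{B\text{ compatible with }\gamma\}}\,e^{\partial_\gamma W(B)},\qquad p_\gamma=\frac{z_\gamma R_\gamma}{1+z_\gamma R_\gamma}.$$
By (IV.4), $\|R_\gamma\|_*\le e^{(\rho+M)|\gamma|}$. Thus $\|p_\gamma\|_*\le\rho_\gamma/2$ for small $\varepsilon$.

Suppose first that the partition function $\Xi$ is non-zero. Let $m(S)=\langle\mathbf 1_{S\subset B}\rangle$. For $\gamma\in S$, sum over the presence of $\gamma$ and expand $p_\gamma$ about $S\setminus\gamma$. This gives
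$$m(S)=\sum_{S'}\partial_{S'}p_\gamma(S\setminus\gamma)\;m\big((S\setminus\gamma)\cup S'\big),\qquad m(\emptyset)=1.\tag{A.12}$$
Taking the supremum of $|m(S)|/\rho^S$ shows that $|m(S)|\le\rho^S$.

Replace $z$ by $\xi z$, with $|\xi|\le1$. The logarithmic derivative $\xi\Xi'/\Xi=\sum_\gamma m(\{\gamma\})$ is bounded away from the zeros of the polynomial $\Xi(\xi)$. Hence there are no such zeros. Since
$$\langle f\rangle=\sum_S\partial_Sf(\emptyset)\,m(S),$$
assertion (1) follows.

For (2), put $\varphi(\gamma)=\max_{I_\gamma}\varphi$ and $\varphi(S)=\sum_{\gamma\in S}\varphi(\gamma)$. Define
$$[f]=\sup_B\sum_S\rho^S\,|\partial_Sf(B)|\,\varphi(S).$$
The Leibniz rule gives $[fh]\le[f]\,\|h\|_*+\|f\|_*\,[h]$.

If $\gamma$ and $\gamma'$ both meet the interval $I_f$ of a term of $W$, slowness gives
$$\varphi(\gamma')\le C|I_f|^{1/2}|\gamma'|^3\varphi(\gamma).$$
The ratio $r^S/\rho^S$ absorbs the powers of $|\gamma'|$. By (IV.4), $[\partial_\gamma W]\le CM|\gamma|\varphi(\gamma)$. The compatibility indicator contributes at most $C^{|\gamma|}\varphi(\gamma)$.

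Expanding $p_\gamma$ in powers of $z_\gamma R_\gamma$, we obtain, for small $\varepsilon$,
$$[p_\gamma]\le\tfrac12\rho_\gamma\varphi(\gamma),\qquad\|p_\gamma-p'_\gamma\|_*\le\tfrac12\rho_\gamma\varphi(\gamma).$$
The second bound uses the hypothesis in (2).

Let $D(S)=|m(S)-m'(S)|/\rho^S$ and $\vartheta=\sup_S(D(S)-\varphi(S))_+\le2$. Subtracting the two equations (A.12) gives
$$D(S)\le\tfrac12\big(\varphi(S\setminus\gamma)+\vartheta\big)+\varphi(\gamma)\le\varphi(S)+\tfrac12\vartheta .$$
Hence $\vartheta=0$. Therefore
$$|\langle f\rangle-\langle f\rangle'|\le\sum_\gamma\rho_\gamma\,\varphi(\gamma)\,\|\partial_\gamma f\|\le C\sum_tw_f(t)\varphi(t).$$
This proves (2). For (3), apply (2) to $W'=W+\xi h$, with $M+1$ in place of $M$, and let $\xi\to0$. ∎
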